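\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fI}{\mathfrak I}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Tr}{\operatorname{Tr}}

\title{\bf Coset Subnets\\ and the Number of Intermediate Subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

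\begin{document}
\maketitle

\begin{abstract}
Let $\A$ be an irreducible local conformal net on $S^1$, let $\B$ be a
completely rational subnet of arbitrary index, and let $\B^c$ be its coset.
We prove that $[\A:\B\vee\B^c]\leq\mu_\B$, and that this bound is attained.
It follows that $\A$ is completely rational iff $\B^c$ is. This removes the
cofiniteness assumption from Longo's results on the heredity of complete
rationality, and shows that the loop group coset models of all semisimple
pairs $H\subset G$ are completely rational. We also prove that an
irreducible inclusion of factors of index $n$ has at most
$28\log_2(8n)\,n^{\frac14\log_2 n+\frac12}$ intermediate subfactors. The
general bounds known so far were exponential in $n$. The coefficient
$\frac14$ is optimal.
\end{abstract}

\section{Introduction}

A conformal net $\A$ on $S^1$ is called \emph{completely rational} if it is
split, strongly additive, and its 2-interval inclusion has finite index
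$\mu_\A$. By Kawahigashi, Longo and M\"uger \cite{KLM} the representations
of such a net form a modular tensor category. One therefore wants to know
which constructions of Conformal Field Theory preserve this class.

For subnets $\B\subset\A$ of finite index the answer is Longo's theorem
\cite{L}, which extends a result of Xu on orbifolds \cite{X2}: if one of the
two nets is completely rational, so is the other. A subnet of infinite index
may have a non-trivial relative commutant $\B^c$, the \emph{coset} subnet.
The theorem then applies provided $\B$ is \emph{cofinite}, that is
$[\A:\B\vee\B^c]<\infty$.

Cofiniteness has had to be verified model by model. Xu introduced the notion
and established it for several families of loop group inclusions of type $A$
\cite{X1}, and these are the coset models treated in \cite{L}. For a
completely rational $\B$ with $\B^c=\mathbb C$ it was proved by Kawahigashi
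and Longo \cite[Prop.~2.3]{KaL}. In the structure theory of cosets it appears
as a hypothesis; for completely rational $\A$ and $\B$ it is equivalent to
the complete rationality of $\B^c$, see \cite[Prop.~2.11]{X3}.

We shall prove that this hypothesis always holds. If $\B$ is a completely
rational subnet of an arbitrary irreducible local conformal net $\A$, then
\[
[\A:\B\vee\B^c]\leq\mu_\B
\]
(Theorem \ref{main}). In particular \emph{the coset of two completely
rational nets is completely rational}. Together with Longo's theorem, this
identifies the completely rational subnets of a completely rational net:
they are exactly the cofinite ones. Equality holds in the bound when $\A$ is
completely rational with $\mu_\A=1$ and $\B=\B^{cc}$. An example shows that
the split property of $\B$ cannot be omitted.

The proof uses no representation theory. We show that the vacuum preserving
expectation of $\A(I)$ onto $\B(I)\vee\B^c(I)$ is a finite average over a
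Pimsner--Popa basis for a 2-interval inclusion of $\B$, the two intervals
being placed on either side of $I$. The same kind of average shows that, at
finite index, the split property and strong additivity are each hereditary
with no further assumption (Proposition \ref{separate}).

Our second subject is the set $\fI(\N,\M)$ of intermediate subfactors of an
irreducible inclusion $\N\subset\M$ of finite index $n$. This set is finite
\cite{W2,TW}, and the first explicit bound, $(n^2)^{n^2}$, is in \cite{L}.
Bakshi, Das, Liu and Ren \cite{BDLR} obtained $\min\{9^n,n^n\}$, and a
quasi-polynomial bound when $\N'\cap\M_1$ is abelian, $\M_1$ being the Jones
extension. Recently Azzouz, M.~Ghosh and Palcoux \cite{AGP} obtained
$2^{D-1}$, where $D=\dim\N'\cap\M_1\leq n$. I.~Ghosh and Kumar \cite{GK}
lowered this to essentially $3/2$ times the kissing number in dimension
$D-2$, which is still exponential. We shall prove, for factors of any type,
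that
\[
|\fI(\N,\M)|\leq 28\log_2(8n)\; n^{\frac14\log_2 n+\frac12}
\]
(Theorem \ref{count}). Crossed products by $\mathbb Z_2^d$ show that this is
the true order of growth up to a factor $O(\sqrt n\log n)$ when $n=2^d$.

Two ideas in this proof come from Quantum Information Theory. One is the
test used by Ettinger, H\o yer and Knill \cite{EHK} to recognize a hidden
subgroup from a few copies of a state, for which we find a subfactor
analogue. The other is an inequality of Albarelli, Branford and Rubio
\cite{ABR} for the square root measurement. We also use an angle estimate of
\cite{GK}. Proofs of the last two are included.

\section{On the number of intermediate subfactors}

This section concerns a single inclusion of factors. The proof of Theorem
\ref{main} needs from it only Lemma \ref{average}.

\subsection{Averages and Jones projections}

We use the following standard facts \cite{J,PP,Ko,W1,KoL}. Let
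$\N\subset\M$ be factors and $\e:\M\to\N$ a normal faithful expectation. Its
index is the least $n$ such that $n\e-{\rm id}$ is completely positive, and
$[\M:\N]=[\N':\M']$ denotes the minimal index. If $\e$ has finite index $n$,
there is a finite \emph{basis} $\{m_k\}\subset\M$, namely
\[
x=\sum_k m_k\,\e(m_k^*x),\qquad x\in\M ,
\]
and every basis satisfies $\sum_k m_km_k^*=n$. No orthogonality is required.
The next lemma is well known.

\begin{lemma}\label{average}
The basis can be chosen to contain $1$. With this choice the formula
\[
F(x)=n^{-1}\sum_k m_k\,x\,m_k^*
\]
defines a normal expectation $F:\N'\to\M'$, and $nF-{\rm id}$ is completely
positive.
\end{lemma}

\begin{proof}
If $\{u_k\}$ is a basis, so is the family formed by $1$ and the elements
$u_k-\e(u_k)$. For $x\in\N'$ and $y\in\M$ we have
\[
y\sum_k m_kxm_k^*=\sum_{k,l}m_l\,\e(m_l^*ym_k)\,x\,m_k^*
=\sum_{k,l}m_l\,x\,\e(m_l^*ym_k)\,m_k^*=\sum_l m_lxm_l^*\,y .
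\]
Thus $F(x)\in\M'$. Clearly $F$ fixes $\M'$, and one of the terms of $nF$ is
the identity map.
\end{proof}

For the rest of this section $\N\subset\M$ is irreducible with
$n\equiv[\M:\N]<\infty$, and $\fI(\N,\M)$ is the set of intermediate von
Neumann algebras, $\N$ and $\M$ included. Reduction by a non-zero
$\sigma$-finite projection of $\N$ preserves irreducibility and indices, and
is one-to-one on $\fI(\N,\M)$. So we may take a faithful normal state
$\omega$ on $\N$ and let $\M$ act on the GNS space $\cH$ of $\omega\cdot\e$,
with cyclic vector $\Om$. Scalar products are linear in the second variable.

For $\R\in\fI(\N,\M)$ let $\e_\R$ be the expectation of $\M$ onto $\R$, let
$e_\R$ be the projection onto $\overline{\R\Om}$, and let
$\R_1={\rm span}\,\M e_\R\M$ be the Jones extension. For $\R=\N$ we write
instead $e$ and $\M_1$. The inclusions $\M\subset\R_1\subset\M_1$ are
irreducible and have finite index, so there are unique expectations
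\[
\e':\M_1\to\M,\qquad G_\R:\M_1\to\R_1,\qquad \e'\cdot G_\R=\e' .
\]
The algebra $\fD\equiv\N'\cap\M_1$ is finite-dimensional and contains every
$e_\R$. The restriction of $\e'$ to $\fD$ is scalar valued. It is a faithful
tracial state $\tau$, because $\e\cdot\e'$ is a minimal expectation
\cite{KoL}. We have
\begin{equation}\label{basic}
\tau(e_\R)=[\M:\R]^{-1},\qquad G_\R(e)=[\R:\N]^{-1}e_\R .
\end{equation}
To see the second formula, compare $\e'(e\,xe_\R y)=n^{-1}\e_\R(x)y$ with
$\e'(e_\R\,xe_\R y)=[\M:\R]^{-1}\e_\R(x)y$ for $x,y\in\M$.

The following estimate, and the idea of its proof, are taken from \cite{GK},
which builds on \cite{BDLR}.

\begin{lemma}\label{angle}
If $\R,\cS\in\fI(\N,\M)$ and $\R\not\subset\cS$, then
$\tau(e_\R e_\cS)\leq\frac12\tau(e_\R)$.
\end{lemma}

\begin{proof}
Put $p=e_\R$ and $q=e_\cS$. If $\{u_k\}$ is a basis for $\N\subset\R$, then
$p=\sum u_keu_k^*$, so by (\ref{basic})
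\[
h\equiv G_\cS(p)=[\cS:\N]^{-1}\sum_k u_kqu_k^* .
\]
This operator commutes with $\R$ because $p$ does. As $\cS_1q=\M q$, we have
$hq=tq$ for a unique $t\in\M$. By uniqueness $t$ commutes with $\N$, so it is
a scalar, and $t\tau(q)=\tau(pq)\geq\tau(e)>0$. Therefore
$h^2=[\cS:\N]^{-1}\sum u_khqu_k^*=th$, and $f\equiv t^{-1}h$ is a projection
of $\N'\cap\cS_1$ with $f\geq q$.

If $f=q$, then $q$ commutes with $\R$, which gives $\R\subset\cS$. Thus
$f-q\neq0$. The index inequality for $\M\subset\cS_1$ reads
$\tau(f-q)1\geq\tau(q)(f-q)$, so $\tau(f)\geq2\tau(q)$. Hence
$\tau(p)=t\tau(f)\geq2t\tau(q)=2\tau(pq)$.
\end{proof}

Let $\K$ be the space $\fD$ with scalar product $(c,a)=\tau(c^*a)$. The map
$G_\R$ restricts to an orthogonal projection $g_\R$ of $\K$. By
(\ref{basic}) the vectors $\xi_\R\equiv[\M:\R]^{1/2}e_\R\in\K$ have norm one
and
\begin{equation}\label{gxi}
g_\R\,\xi_\N=[\R:\N]^{-1/2}\,\xi_\R .
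\end{equation}
Denote by $\fC$ the commutant in $B(\K)$ of all the $g_\R$. We now construct
one operator which, given $\xi_\R$, distinguishes $e_\R\cH$ from its
orthogonal complement. For a crossed product by a finite group it is the
multiplicative unitary.

\begin{lemma}\label{W}
There is a contraction $W\in\fC\otimes\fD$ on $\K\otimes\cH$ such that, for
every $\R\in\fI(\N,\M)$, both $W$ and $W^*$
\begin{description}
\item[$(a)$] fix each vector of $\xi_\R\otimes e_\R\cH$;
\item[$(b)$] map $\xi_\R\otimes(1-e_\R)\cH$ into
$\xi_\R^{\perp}\otimes(1-e_\R)\cH$.
\end{description}
\end{lemma}

\begin{proof}
Let $\varphi=\omega\cdot\e\cdot\e'$, with GNS vector $\Om_1$. The modular
group of $\varphi$ preserves $\N$, hence $\fD$. It is trivial on $\fD$,
where $\varphi$ is the trace $\tau$. So $\fD$ lies in the centralizer of
$\varphi$, and for $a,c\in\fD$, $x,y\in\M$,
\[
\varphi(c^*y^*xa)=\varphi(y^*xac^*)=\tau(c^*a)\,\varphi(y^*x)
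=\varphi(y^*c^*ax) .
\]
Thus $V_1(a\otimes x\Om)=xa\Om_1$ and $V_2(a\otimes x\Om)=ax\Om_1$ define
isometries on $\K\otimes\cH$. Set $W\equiv V_2^*V_1$.

Define $W_{c,a}\in B(\cH)$ by $(w,W_{c,a}v)=(c\otimes w,W(a\otimes v))$. Then
\[
W_{c,a}\,x\Om=\e'(c^*xa)\Om,\qquad (W_{c,a})^*=W_{c^*,a^*} ,
\]
the latter because $\overline{\varphi(y^*c^*xa)}=\varphi(x^*cya^*)$. The
operator $W_{c,a}$ commutes with $\N$ and equals
$\sum_k\e'(c^*m_ka)em_k^*$, so it belongs to $\fD$. Moreover
\[
\e'(c^*xG_\R(a))=\e'(G_\R(c)^*xG_\R(a))=\e'(G_\R(c)^*xa) ,
\]
which says that $W$ commutes with $g_\R\otimes1$. Hence $W\in\fC\otimes\fD$.

Let $p=e_\R$. For $x\in\R$ we have $\e'(c^*xp)=\tau(c^*p)x$ and
$\e'(pxa)=\tau(pa)x$. Using also the formula for the adjoint, we get for all
$a,c\in\fD$
\[
W_{c,p}\,p=p\,W_{c,p}=(c,p)\,p,\qquad W_{p,a}\,p=p\,W_{p,a}=(p,a)\,p .
\]
These relations give $(a)$, and show that $W$ and $W^*$ map
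$\xi_\R\otimes(1-p)\cH$ into $\K\otimes(1-p)\cH$. Finally
$\e'(pxp)=\tau(p)\e_\R(x)$ for $x\in\M$, namely $W_{\xi_\R,\xi_\R}=p$. This
vanishes on $(1-p)\cH$, and $(b)$ follows.
\end{proof}

\subsection{A quasi-polynomial bound}

Fix $0<\theta<1$. We divide $\fI(\N,\M)$ into the classes
\[
\fI_r\equiv\{\R:\ \theta\,2^{r-1}<[\M:\R]\leq\theta\,2^r\},
\qquad r=1,2,\dots
\]

\begin{proposition}\label{class}
For every $r\geq1$,
\[
\sum_{\R\in\fI_r}[\R:\N]^{-r}\leq\frac4{1-\theta}\ .
\]
\end{proposition}

\begin{proof}
We let $\R$ and $\cS$ run through a non-empty finite subset of $\fI_r$. The
ratio of any two of the numbers $\tau(e_\R)$ is less than $2$, so by Lemma
\ref{angle} no member is properly contained in another. By the same lemma,
\begin{equation}\label{far}
\tau((e_\R-e_\cS)^2)=\tau(e_\R)+\tau(e_\cS)-2\tau(e_\R e_\cS)
\geq\tau(e_\R),\qquad\R\neq\cS .
\end{equation}

On $\K^{\otimes r}\otimes\cH$ let $W_i$ be the operator $W$ acting on the
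$i$-th copy of $\K$ and on $\cH$. Set
\[
\Pi\equiv2^{-r}(1+W_1)\cdots(1+W_r),\qquad
X\equiv\tfrac14(\Pi+\Pi^*)\in\fC^{\otimes r}\otimes\fD .
\]
These operators do not depend on $\R$. Fix $\R$ and write $p=e_\R$,
$\Xi=\xi_\R^{\otimes r}$. If $v\in p\cH$, then $\Pi$ and $\Pi^*$ fix
$\Xi\otimes v$.

Let now $v\in(1-p)\cH$. Expand $\Pi=2^{-r}\sum_TW_T$, where
$T\subset\{1,\dots,r\}$ and $W_T$ is the ordered product of the $W_i$,
$i\in T$. Each copy of $\K$ is acted on at most once in $W_T$. By Lemma
\ref{W}$(b)$, the vector $W_T(\Xi\otimes v)$ therefore lies in
$\K_1\otimes\cdots\otimes\K_r\otimes(1-p)\cH$, where $\K_i=\xi_\R^\perp$ for
$i\in T$ and $\K_i=\mathbb C\xi_\R$ otherwise. These $2^r$ vectors are
mutually orthogonal and have norm at most $\|v\|$. So $\Pi(\Xi\otimes v)$
lies in $\K^{\otimes r}\otimes(1-p)\cH$ and has norm at most
$2^{-r/2}\|v\|$. The same is true for $\Pi^*$.

Combining the two cases, we have for every $v\in\cH$
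\[
\|(X-1\otimes p)(\Xi\otimes v)\|^2\leq\tfrac14\|pv\|^2+\tfrac14\,2^{-r}\|v\|^2 .
\]
With $\omega_\Xi$ the vector state of $\Xi$, this is the inequality
$(\omega_\Xi\otimes{\rm id})((X-1\otimes p)^2)\leq\frac14(p+2^{-r})$ in
$\fD$. Since $2^{-r}\leq\theta\tau(p)$, we obtain
\begin{equation}\label{variance}
(\omega_\Xi\otimes\tau)((X-1\otimes p)^2)\leq\frac{1+\theta}4\,\tau(p) .
\end{equation}

Next consider the positive functionals
\[
\psi_\R\equiv[\R:\N]^{-r}\,\omega_{\xi_\R^{\otimes r}},\qquad
\sigma\equiv\omega_{\xi_\N^{\otimes r}}
\]
on $\fC^{\otimes r}$. The projection $g_\R^{\otimes r}$ commutes with this
algebra, so (\ref{gxi}) gives
\begin{equation}\label{dom}
\psi_\R\leq\sigma .
\end{equation}

Choose an orthonormal basis $\{h_\alpha\}$ of $\K$ made of selfadjoint
elements. Write $X=\sum X_\alpha\otimes h_\alpha$ and
$e_\R=\sum x_{\R,\alpha}h_\alpha$. Then $X_\alpha$ is selfadjoint,
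$x_{\R,\alpha}$ is real, and
\[
({\rm id}\otimes\tau)((X-1\otimes e_\R)^2)=\sum_\alpha(X_\alpha-x_{\R,\alpha})^2 .
\]
Lemma \ref{sqrt} below provides positive elements $Q_\R\in\fC^{\otimes r}$
with $\sum Q_\R\leq1$ such that, by (\ref{far}) and (\ref{variance}),
\begin{align*}
\sum_\R\tau(e_\R)\big(\psi_\R(1)-\psi_\R(Q_\R)\big)
&\leq\sum_{\R,\cS}\psi_\R(Q_\cS)\,\tau((e_\R-e_\cS)^2)\\
&\leq\frac{1+\theta}2\sum_\R\tau(e_\R)\psi_\R(1) .
\end{align*}
Rearranging and using (\ref{dom}),
\[
\frac{1-\theta}2\sum_\R\tau(e_\R)\psi_\R(1)
\leq\sum_\R\tau(e_\R)\,\sigma(Q_\R)\leq\max_\R\tau(e_\R)
\leq2\min_\R\tau(e_\R) .
\]
As $\psi_\R(1)=[\R:\N]^{-r}$, the proposition follows.
\end{proof}

\begin{theorem}\label{count}
Let $\N\subset\M$ be an irreducible inclusion of factors with finite index
$n$. Then
\begin{equation}\label{bound}
|\fI(\N,\M)|\leq 28\log_2(8n)\; n^{\frac14\log_2 n+\frac12}\ .
\end{equation}
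\end{theorem}

\begin{proof}
Put $d=\log_2n$ and $\theta=\frac{d+2}{d+3}$. If $\R\in\fI_r$, then
$1\leq[\R:\N]<\theta^{-1}2^{d+1-r}$. In particular $r<d+2$, so
$\theta^{-r}\leq(1+\frac1{d+2})^{d+2}<2.72$. By Proposition \ref{class},
\[
|\fI_r|\leq4(d+3)\cdot2.72\cdot2^{r(d+1-r)} .
\]
Now $r(d+1-r)=s^2-(r-s)^2$ with $s=\frac{d+1}2$. The periodic function
$s\mapsto\sum_{r\in\mathbb Z}2^{-(r-s)^2}$ has positive Fourier
coefficients, so it is bounded by its value at $0$, which is less than
$2.13$. Since $2^{s^2}=2^{1/4}n^{\frac d4+\frac12}$ and
$4\cdot2.72\cdot2.13\cdot2^{1/4}<28$, summing over $r$ gives (\ref{bound}).
\end{proof}

It remains to prove the inequality used above, which is the factor of two
bound of \cite{ABR} in the form we need.

\begin{lemma}\label{sqrt}
Let $\psi_1,\dots,\psi_m$ be positive functionals on a finite-dimensional
C$^*$-algebra. There are positive elements $Q_1,\dots,Q_m$ with
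$\sum_lQ_l\leq1$ and $\sum_l\psi_j(Q_l)=\psi_j(1)$ for all $j$, such that
\[
\sum_{j,l}\psi_j(Q_l)\sum_\alpha(x_{j,\alpha}-x_{l,\alpha})^2
\leq2\sum_j\sum_\alpha\psi_j((X_\alpha-x_{j,\alpha})^2)
\]
for all finite families of selfadjoint elements $X_\alpha$ and real numbers
$x_{j,\alpha}$.
\end{lemma}

\begin{proof}
Let $\rho_j$ be the density of $\psi_j$ with respect to a faithful trace
$\Tr$. Set $\rho=\sum\rho_j$ and $Q_j=\rho^{-1/2}\rho_j\rho^{-1/2}$, where
negative powers are taken on the support of $\rho$. Then $\sum Q_l$ is this
support, and $\psi_j(Q_l)$ is symmetric in $j$ and $l$.

It is enough to treat one value of $\alpha$, which we drop. Put
$Y=\sum x_j\rho_j$, $A=\rho^{-1/4}Y\rho^{-1/4}$ and
$B=\rho^{1/4}X\rho^{1/4}$. The left hand side equals
$2\sum x_j^2\psi_j(1)-2\Tr A^2$. We have $\Tr AB=\sum x_j\psi_j(X)$, and the
Schwarz inequality gives $\Tr B^2\leq\Tr\rho X^2=\sum\psi_j(X^2)$. The claim
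now follows from $\Tr A^2\geq2\Tr AB-\Tr B^2$.
\end{proof}

Let $\M=\N\rtimes\mathbb Z_2^d$ for an outer action, so that $n=2^d$.
Distinct subgroups give distinct intermediate subfactors. The graphs of the
homomorphisms
$\mathbb Z_2^{\lfloor d/2\rfloor}\to\mathbb Z_2^{\lceil d/2\rceil}$ already
provide $2^{\lfloor d^2/4\rfloor}\geq2^{-1/4}n^{\frac14\log_2n}$ of them.
Hence the largest value $f(n)$ of $|\fI(\N,\M)|$ over all irreducible
inclusions of index at most $n$ satisfies
\[
\log_2f(n)=\tfrac14(\log_2n)^2+O(\log n) .
\]
We have not been able to decide whether the factor $\sqrt n\log_2(8n)$ in
(\ref{bound}) can be replaced by a constant.

\section{Conformal subnets and their cosets}

\subsection{Nets and subnets}

Our setting is that of \cite{L}. Intervals are open, connected, non-empty
and non-dense subsets of $S^1$, and $E'$ is the interior of the complement
of $E\subset S^1$. A \emph{conformal net} $\A$ is an isotone and local family
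of von Neumann algebras $\A(I)$ on a Hilbert space $\cH$, covariant under a
positive energy unitary representation $U$ of ${\rm PSL}(2,\mathbb R)$ with
an invariant unit vector $\Om$. Diffeomorphism covariance is not assumed.
All nets are irreducible, namely $\vee_I\A(I)=B(\cH)$. Then each $\A(I)$ is a
factor, $\Om$ is cyclic and separating for it (Reeh--Schlieder), and
$\A(I)'=\A(I')$ (Haag duality).

The net is \emph{strongly additive} if $\A(I)=\A(I_1)\vee\A(I_2)$ whenever
$I_1,I_2$ are the components of $I$ with one point removed. It is
\emph{split} if $a_1\otimes a_2\mapsto a_1a_2$ extends to an isomorphism of
the von Neumann tensor product $\A(I_1)\otimes\A(I_2)$ onto
$\A(I_1)\vee\A(I_2)$ whenever $\bar I_1\cap\bar I_2=\varnothing$.
Equivalently, there is a type $I$ factor between $\A(I)$ and $\A(J)$
whenever $\bar I\subset J$ \cite{DL}. If $E$ is the union of two intervals
with disjoint closures and $\A(E)$ is the algebra they generate, then
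$\mu_\A\equiv[\A(E')':\A(E)]$. For a split and strongly additive net this
does not depend on $E$ \cite{KLM}. The trivial net $\mathbb C$ counts as
completely rational, with $\mu=1$.

A \emph{conformal subnet} $\B\subset\A$ is an isotone, $U$-covariant family
of von Neumann subalgebras $\B(I)\subset\A(I)$. The space
$\cH_\B=\overline{\B(I)\Om}$ does not depend on $I$, and its projection
$E_\B$ commutes with $U$. Restriction to $\cH_\B$ is faithful on each
$\B(I)$ and gives a conformal net, to which the properties of $\B$ refer.
There are normal faithful expectations $\e_I:\A(I)\to\B(I)$ with
\begin{equation}\label{consistent}
\e_I(a)\Om=E_\B\,a\Om,\qquad \e_J|_{\A(I)}=\e_I\quad(I\subset J),
\end{equation}
see \cite[Lemma 13]{L}. We write $[\A:\B]=[\A(I):\B(I)]$.

The \emph{coset} of $\B$ is the subnet
$\B^c(I)\equiv(\vee_L\B(L))'\cap\A(I)$. One has $\B\subset\B^{cc}$ and
$\B^{ccc}=\B^c$. For $c\in\B^c(I)$ the element $\e_I(c)$ is central in
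$\B(I)$, hence scalar. So the vacuum is a product state on
$\B(I)\vee\B^c(I)$, and the subnet $\B\vee\B^c$ is isomorphic to
$\B\otimes\B^c$. If $\B$ is strongly additive, every $\B(L)$ is contained in
$\B(I)\vee\B(I')$, and therefore
\begin{equation}\label{relcomm}
\B^c(I)=\B(I)'\cap\A(I) .
\end{equation}

\subsection{Subnets of finite index}\label{finite}

We shall use the following results of \cite{L}, where $[\A:\B]<\infty$ in
{\bf A} and {\bf B}.
\begin{itemize}
\item[{\bf A.}] The inclusion $\B(I)\subset\A(I)$ is irreducible, and each
intermediate von Neumann algebra is of the form $\cL(I)$ for a conformal
subnet $\cL$ \cite[Lemma 14, Theorem 21]{L}.
\item[{\bf B.}] If $\B$ is strongly additive, so is $\A$. The net $\A$ is
completely rational iff $\B$ is, and then $\mu_\B=[\A:\B]^2\mu_\A$
\cite[Lemmata 22, 23, Theorem 24]{L}.
\item[{\bf C.}] A tensor product of two nets is split, strongly additive or
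completely rational iff both nets have that property \cite[Lemma 25]{L}.
The $\mu$-index is multiplicative, as the minimal index is.
\end{itemize}
In \cite{L} the split property is passed from $\B$ to $\A$ when
$\mu_\B<\infty$, and strong additivity from $\A$ to $\B$ when $\A$ is split.
Neither assumption is needed.

\begin{proposition}\label{separate}
Let $\B\subset\A$ be a conformal subnet with finite index. Then $\A$ is
split iff $\B$ is split, and $\A$ is strongly additive iff $\B$ is strongly
additive.
\end{proposition}

\begin{proof}
The split property passes to subnets by restriction. Let $\B$ be split and
let $I_1,I_2$ have disjoint closures. They lie in a common interval, so
multiplication extends to a normal homomorphism
$\pi:\B(I_1)\otimes\B(I_2)\to B(\cH)$. With $\{m_k\}$ and $\{m'_l\}$ bases
for $\e_{I_1}$ and $\e_{I_2}$, the map
\[
x\in\A(I_1)\otimes\A(I_2)\mapsto\sum_{k,l}m_km'_l\;
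\pi\big((\e_{I_1}\otimes\e_{I_2})((m_k\otimes m'_l)^*x)\big)
\]
is $\sigma$-weakly continuous and sends $a_1\otimes a_2$ to $a_1a_2$. It is
thus a normal homomorphism of a factor onto $\A(I_1)\vee\A(I_2)$, and $\A$
is split.

Let now $\A$ be strongly additive. By covariance we may work on the real
line with $I_1=(-1,0)$, $I_2=(0,1)$ and $I=(-1,1)$. As in \cite{X2,L} we
consider $\N\equiv\A(I_1)\vee\B(I_2)$. Duality and strong additivity give
$\A(I_1)'\cap\A(I)=\A(I_2)$, so $\N'\cap\A(I)=\mathbb C$ by {\bf A}. The map
$F$ of Lemma \ref{average} for $\B(I_2)\subset\A(I_2)$ preserves commutation
with $\A(I_1)$. It therefore restricts to a finite-index expectation of
$\N'$ onto $\A(I_1)'\cap\A(I_2)'=\A(I)'$. Thus $[\A(I):\N]<\infty$, and there
is a normal expectation $\nu:\A(I)\to\N$.

We have $\nu(\A(I_2))\subset\A(I_1)'\cap\A(I)=\A(I_2)$, so $\nu$ restricts to
an expectation of $\A(I_2)$ onto $\N\cap\A(I_2)$. By {\bf A} this algebra is
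$\cL(I_2)$ for a conformal subnet $\cL$, and by irreducibility the
restriction of $\nu$ is the vacuum preserving expectation. Let $\alpha_t$ be
the automorphism implementing the dilation $x\mapsto tx$, $0<t\leq1$. For
$a_j\in\A(I_j)$ we get
\[
(\Om,\nu(\alpha_t(a_1a_2))\Om)=(\alpha_t(a_1^*)\Om,E_\cL\,\alpha_t(a_2)\Om)
=(a_1^*\Om,E_\cL\,a_2\Om) .
\]
As $\cap_t\A((-t,t))=\mathbb C$, the operators $\alpha_t(a_1a_2)$ converge
$\sigma$-weakly to the scalar $(a_1^*\Om,a_2\Om)$ when $t\to0$. Since $\nu$
is normal, $(a_1^*\Om,a_2\Om)=(a_1^*\Om,E_\cL a_2\Om)$. By Reeh--Schlieder
$E_\cL=1$, so $\cL=\A$ and $\N=\A(I)$. Applying $\e_I$ we find
$\B(I)=\B(I_1)\vee\B(I_2)$. The converse is contained in {\bf B}.
\end{proof}

\subsection{Complete rationality passes to cosets}

We can now state our main result. No assumption is made on $[\A:\B]$.

\begin{theorem}\label{main}
Let $\A$ be an irreducible local conformal net on $S^1$ and $\B\subset\A$ a
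completely rational conformal subnet. Then $\B$ is cofinite, and
\begin{equation}\label{cof}
[\A:\B\vee\B^c]\leq\mu_\B\ .
\end{equation}
Moreover $\A$ is split (resp.\ strongly additive, completely rational) iff
$\B^c$ is. In the completely rational case
\begin{equation}\label{mu}
\mu_\B\,\mu_{\B^c}=[\A:\B\vee\B^c]^2\mu_\A,\qquad
\mu_\A/\mu_\B\leq\mu_{\B^c}\leq\mu_\A\,\mu_\B\ .
\end{equation}
\end{theorem}

\noindent The proof is in Subsection \ref{pf}. We first draw some
consequences.

\subsubsection{Completely rational subnets and coset models}

\begin{corollary}\label{tfae}
For an arbitrary conformal subnet $\B\subset\A$ the following are
equivalent:
\begin{description}
\item[$(i)$] $\A$ and $\B$ are completely rational;
\item[$(ii)$] $\B$ and $\B^c$ are completely rational;
\item[$(iii)$] $\A$ is completely rational and $\B$ is cofinite;
\item[$(iv)$] $\A$ and $\B^c$ are completely rational and
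$[\B^{cc}:\B]<\infty$.
\end{description}
\end{corollary}

\begin{proof}
Theorem \ref{main} gives $(i)\Leftrightarrow(ii)$ and $(i)\Rightarrow(iii)$,
while $(iii)\Rightarrow(ii)$ follows from {\bf B} and {\bf C}.

Assume $(i)$, hence also $(ii)$. By (\ref{relcomm}),
$\B(I)'\cap\B^{cc}(I)$ lies in the center of $\B^c(I)$, so the coset of $\B$
in $\B^{cc}$ is trivial. Applying (\ref{cof}) to $\B\subset\B^{cc}$ we get
$[\B^{cc}:\B]\leq\mu_\B$, and $(iv)$ holds. If $(iv)$ holds, $\B^{cc}$ is
completely rational by Theorem \ref{main} for $\B^c\subset\A$, and then so
is $\B$ by {\bf B}.
\end{proof}

When $[\A:\B]<\infty$ the coset is trivial, and $(ii)\Leftrightarrow(iii)$
reduces to Longo's theorem. The next corollary shows that (\ref{cof}) is
sharp.

\begin{corollary}
Let $\B\subset\A$ be completely rational nets with $\mu_\A=1$ and
$\B=\B^{cc}$. Then $[\A:\B\vee\B^c]=\mu_\B=\mu_{\B^c}$.
\end{corollary}

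\begin{proof}
By Theorem \ref{main}, applied to $\B$ and to $\B^c$, the index is at most
$\min\{\mu_\B,\mu_{\B^c}\}$. By (\ref{mu}) its square is
$\mu_\B\mu_{\B^c}$.
\end{proof}

An instance is $SU(2)_1\subset(E_8)_1$. Here $\mu_\B=2$, and $\B=\B^{cc}$
because $[\B^{cc}:\B]^2\leq\mu_\B<4$.

Let now $G$ be a simply connected semisimple compact Lie group, and $G_k$
the net of the vacuum representation of its loop group at level $k$. For a
connected semisimple subgroup $H\subset G$, the loops in the universal cover
of $H$ generate a subnet, denoted by $H\subset G_k$. It is the loop group
net of that cover at the induced level.

\begin{corollary}
For all such $G$, $H$ and $k$, the subnet $H\subset G_k$ is cofinite and its
coset is completely rational.
\end{corollary}

\begin{proof}
The loop group nets of simply connected semisimple compact groups are
completely rational at all positive integer levels, by Tener \cite{Te}
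together with \cite{LX}. So Theorem \ref{main} applies.
\end{proof}

By \cite{KLM}, each of these coset models has finitely many sectors, all of
finite dimension, and its representation category is modular.

\subsubsection{Proof of Theorem \ref{main}}\label{pf}

Choose intervals $I,J$ with $\bar I\subset J$, and let $I_1,I_2$ be the
components of $J\smallsetminus\bar I$. On the Hilbert space of $\A$ set
\[
\cP\equiv\B(I_1)\vee\B(I_2)\ \subset\ \cQ\equiv\B(I)'\cap\B(J) .
\]
Restriction to $\cH_\B$ is faithful on $\B(J)$, and by Haag duality for $\B$
it carries $\cQ$ onto $(\B(I)\vee\B(J'))'$. Thus $\cP\subset\cQ$ is
isomorphic to a 2-interval inclusion of $\B$, and it is an inclusion of
factors of index $\mu_\B$. We write $\D\equiv\B\vee\B^c$.

\begin{lemma}\label{key}
$\cQ'\cap\A(J)\subset\D(J)$.
\end{lemma}

\begin{proof}
As $\B$ is split, there is a type $I$ factor $\F$ with
$\B(I)\subset\F\subset\B(J)$. Decompose $\cH=\cH_1\otimes\cH_2$ so that
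$\F=B(\cH_1)\otimes1$. Both $\B(J)$ and $\A(J)$ contain $\F$, so
\[
\B(J)=B(\cH_1)\otimes\N_0,\qquad\A(J)=B(\cH_1)\otimes\M_0
\]
for von Neumann algebras $\N_0\subset\M_0$ on $\cH_2$. Now
$1\otimes\N_0=\F'\cap\B(J)$ is contained in $\cQ$. Hence
\[
\cQ'\cap\A(J)\subset B(\cH_1)\otimes(\N_0'\cap\M_0)
=\F\vee(\B(J)'\cap\A(J)) .
\]
By (\ref{relcomm}) the last algebra is $\F\vee\B^c(J)\subset\D(J)$.
\end{proof}

\begin{proposition}\label{formula}
Let $\{m_k\}$ be a basis containing $1$ for the minimal expectation of $\cQ$
onto $\cP$. The vacuum preserving expectation $\e_I:\A(I)\to\D(I)$ is given
by
\[
\e_I(a)=\mu_\B^{-1}\sum_km_k\,a\,m_k^*,\qquad a\in\A(I) .
\]
\end{proposition}

\begin{proof}
Let $F:\cP'\to\cQ'$ be the map of Lemma \ref{average}. By locality
$\A(I)\subset\cP'$, and the right hand side above is $F(a)$. It lies in
$\A(J)$, because $m_k\in\B(J)$. By Lemma \ref{key} it therefore lies in
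$\D(J)$. The expectation $\e_J:\A(J)\to\D(J)$ is a bimodule map over
$\B(J)$, so (\ref{consistent}) gives
\[
F(a)=\e_J(F(a))=F(\e_J(a))=F(\e_I(a)) .
\]
Both $\B(I)$ and $\B^c(I)$ commute with $\cQ$. Thus $\e_I(a)\in\cQ'$ and
$F(\e_I(a))=\e_I(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
One of the $m_k$ in Proposition \ref{formula} equals $1$, so
$\mu_\B\e_I-{\rm id}$ is completely positive on $\A(I)$. This is
(\ref{cof}). Hence $\D\simeq\B\otimes\B^c$ is a finite-index subnet of $\A$.
The three equivalences follow from Proposition \ref{separate}, {\bf B} and
{\bf C}. The identity in (\ref{mu}) is $\mu_\D=[\A:\D]^2\mu_\A$, and the two
inequalities follow from $1\leq[\A:\D]\leq\mu_\B$.
\end{proof}

\subsubsection{Case of a non-split subnet}

The split property entered through Lemma \ref{key}, and the theorem fails
without it.

\begin{proposition}
There are conformal nets $\B\subset\A$, both strongly additive and with
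trivial 2-interval inclusions, such that $\B^c=\mathbb C$ and
$[\A:\B]=\infty$.
\end{proposition}

\begin{proof}
Let $\A_0$ be the $E_8$ lattice net, which is completely rational with
$\mu_{\A_0}=1$ \cite{DX}. Pairing with a primitive lattice vector defines a
vacuum preserving action of the circle group $\mathbb T$ on $\A_0$, in which
every charge $m\in\mathbb Z$ occurs. Let $\A$ be the tensor product of
countably many copies of $\A_0$ along the vacuum vectors, cf.\ \cite{CW}. It
is a strongly additive conformal net, and $\A(E)'=\A(E')$ for 2-intervals
$E$ by the commutation theorem for tensor products. Let $V$ be the diagonal
representation of $\mathbb T$ and $\B\equiv\A^{\mathbb T}$. We claim that
\begin{equation}\label{fixed}
\B(I_1)\vee\B(I_2)=(\A(I_1)\vee\A(I_2))^{\mathbb T}
\end{equation}
for any two disjoint intervals.

The right hand side is weakly spanned by the products $ab$, with
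$a\in\A(I_1)$ of some charge $m$ and $b\in\A(I_2)$ of charge $-m$. By
Reeh--Schlieder there are $u\in\A_0(I_1)$ of charge $-m$ and
$v\in\A_0(I_2)$ of charge $m$ such that $uv$ has vacuum expectation $1$. Let
$u_k,v_k$ be their copies in the $k$-th tensor factor. Then $(au_k)(bv_k)$
belongs to the left hand side and converges weakly to $ab$. This proves
(\ref{fixed}).

In particular $\B$ is strongly additive. On $\cH$ we also get
$\B(E)'=\A(E')\vee V(\mathbb T)''$. The compression of this algebra to the
space $\cH_\B$ of $V$-invariant vectors is the restriction of
$\A(E')^{\mathbb T}=\B(E')$, so the 2-interval inclusions of $\B$ are
trivial. Next $\B(I)\vee\B(I')=V(\mathbb T)'$, so an element of
$\B(I)'\cap\A(I)$ lies in $V(\mathbb T)''$. It maps $\Om$ to a multiple of
$\Om$, and is thus a scalar. Finally, the finite subgroups of $\mathbb T$
give infinitely many distinct fixed point algebras between $\B(I)$ and
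$\A(I)$, so the index is infinite.
\end{proof}

\noindent{\bf Remark.} A diffeomorphism covariant net is split \cite{MTW},
and it is strongly additive if its $\mu$-index is finite \cite{LX}. For such
a net $\B$ the inequality (\ref{cof}) therefore holds in $[1,\infty]$ with
no assumption at all. For nets that are only M\"obius covariant we used
strong additivity in (\ref{relcomm}), and we do not know whether it can be
dropped. Our results concern nets only: we do not prove that the commutant
of a strongly rational subalgebra in a strongly rational vertex operator
algebra is again strongly rational.

\begin{thebibliography}{99}

\bibitem{ABR} F. Albarelli, D. Branford, J. Rubio, {\it Measurement
incompatibility in Bayesian multiparameter quantum estimation},
arXiv:2511.16645.

\bibitem{AGP} T. A. Azzouz, M. Ghosh, S. Palcoux, {\it Local Ocneanu
rigidity for separable algebra objects}, arXiv:2609.10440.

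\bibitem{BDLR} K. C. Bakshi, S. Das, Z. Liu, Y. Ren, {\it An angle between
intermediate subfactors and its rigidity}, Trans. Amer. Math. Soc. {\bf 371}
(2019).

\bibitem{CW} S. Carpi, M. Weiner, {\it On the uniqueness of diffeomorphism
symmetry in conformal field theory}, Commun. Math. Phys. {\bf 258} (2005).

\bibitem{DX} C. Dong, F. Xu, {\it Conformal nets associated with lattices
and their orbifolds}, Adv. Math. {\bf 206} (2006).

\bibitem{DL} S. Doplicher, R. Longo, {\it Standard and split inclusions of
von Neumann algebras}, Invent. Math. {\bf 75} (1984).

\bibitem{EHK} M. Ettinger, P. H\o yer, E. Knill, {\it The quantum query
complexity of the hidden subgroup problem is polynomial}, Inform. Process.
Lett. {\bf 91} (2004).

\bibitem{GK} I. Ghosh, S. Kumar, {\it Interior angles and perturbations of
intermediate $C^*$-subalgebras}, arXiv:2612.38931.

\bibitem{J} V. F. R. Jones, {\it Index for subfactors}, Invent. Math.
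{\bf 72} (1983).

\bibitem{KaL} Y. Kawahigashi, R. Longo, {\it Classification of local
conformal nets. Case $c<1$}, Ann. of Math. {\bf 160} (2004).

\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger, {\it Multi-interval
subfactors and modularity of representations in conformal field theory},
Commun. Math. Phys. {\bf 219} (2001).

\bibitem{Ko} H. Kosaki, {\it Extension of Jones' theory on index to
arbitrary factors}, J. Funct. Anal. {\bf 66} (1986).

\bibitem{KoL} H. Kosaki, R. Longo, {\it A remark on the minimal index of
subfactors}, J. Funct. Anal. {\bf 107} (1992).

\bibitem{L} R. Longo, {\it Conformal subnets and intermediate subfactors},
Commun. Math. Phys. {\bf 237} (2003), arXiv:math/0102196.

\bibitem{LX} R. Longo, F. Xu, {\it Topological sectors and a dichotomy in
conformal field theory}, Commun. Math. Phys. {\bf 251} (2004).

\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner, {\it Conformal
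covariance and the split property}, Commun. Math. Phys. {\bf 357} (2018).

\bibitem{PP} M. Pimsner, S. Popa, {\it Entropy and index for subfactors},
Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986).

\bibitem{Te} J. E. Tener, {\it Fusion and positivity in chiral conformal
field theory}, Geom. Funct. Anal. {\bf 34} (2024), arXiv:1910.08257.

\bibitem{TW} T. Teruya, Y. Watatani, {\it Lattices of intermediate
subfactors for type III factors}, Arch. Math. {\bf 68} (1997).

\bibitem{W1} Y. Watatani, {\it Index for $C^*$-subalgebras}, Mem. Amer.
Math. Soc. {\bf 83} (1990), no.~424.

\bibitem{W2} Y. Watatani, {\it Lattices of intermediate subfactors},
J. Funct. Anal. {\bf 140} (1996).

\bibitem{X1} F. Xu, {\it Algebraic coset conformal field theories}, Commun.
Math. Phys. {\bf 211} (2000).

\bibitem{X2} F. Xu, {\it Algebraic orbifold conformal field theories}, Proc.
Natl. Acad. Sci. USA {\bf 97} (2000).

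\bibitem{X3} F. Xu, {\it Examples of subfactors from conformal field
theory}, arXiv:1608.04119.

\end{thebibliography}

\end{document}
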